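\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\pts}{\mathcal P}
\newcommand{\sphrs}{\mathcal S}
\newcommand{\fam}{\mathcal E}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{A short proof of the Szemer\'edi-Trotter type theorem in $\RR^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

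\begin{abstract}
We give a short proof of Zahl's theorem that $m$ points and $n$ bounded-degree algebraic surfaces in $\RR^4$ with $k$ degrees of freedom determine $O(m^{\frac{k}{2k-1}}n^{\frac{2k-2}{2k-1}}+m+n)$ transverse incidences. The proof does not need Zahl's hypothesis $m\leq n^{\frac{2k+2}{3k}}$, and it applies without change to $s$-dimensional varieties in $\RR^{2s}$. In particular, it gives the bound for $s$-flats in $\RR^{2s}$ conjectured by T\'oth. We use neither polynomial partitioning nor the crossing lemma. The argument consists of a rescaling of vectors, the comparison of rank with Frobenius norm, and dimension counts for spaces of polynomials.
\end{abstract}
\maketitle

\section{Introduction}
Answering a question of Erd\H{o}s, Szemer\'edi and Trotter \cite{ST} showed that $m$ points and $n$ lines in $\RR^2$ determine $O(m^{2/3}n^{2/3}+m+n)$ incidences. Pach and Sharir \cite{PS} extended this to plane curves with $k$ degrees of freedom, and Zahl \cite{Zahl} obtained the Pach-Sharir bound for surfaces in $\RR^4$ that meet transversely. Zahl's proof is long. Our aim is to replace it with an elementary one. Since the dimension plays no role in the new proof, we work with $s$-dimensional varieties in $\RR^{2s}$; Zahl's setting is $s=2$.

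\begin{defn}\label{admissibleDefn}
Fix positive integers $s$, $k$ and $C_0$. Let $\pts\subset\RR^{2s}$ be a finite set. Let $\sphrs$ be a finite collection of $s$-dimensional real algebraic sets in $\RR^{2s}$, each the zero set of a polynomial of degree at most $C_0$. A set $I\subset\{(p,S)\in\pts\times\sphrs\colon p\in S\}$ is \emph{admissible} if it has the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{smoothItem} If $(p,S)\in I$, then $S$ is a smooth $s$-dimensional manifold near $p$. We regard its tangent space $T_pS$ as a linear subspace of $\RR^{2s}$.
\item\label{transverseItem} If $(p,S),(p,S')\in I$ and $S\neq S'$, then $T_pS\cap T_pS'=\{0\}$.
\item\label{freedomItem} Given distinct $p_1,\ldots,p_k\in\pts$, at most $C_0$ sets $S\in\sphrs$ satisfy $(p_i,S)\in I$ for every $i$.
\end{enumerate}
\end{defn}

\begin{thm}[Transverse incidences in $\RR^{2s}$]\label{mainThm}
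Let $\pts$ and $\sphrs$ be as in Definition \ref{admissibleDefn}, with $|\pts|=m$ and $|\sphrs|=n$. Every admissible set $I$ satisfies
\begin{equation}\label{mainBound}
|I|\leq C_1\Big(m^{\frac{k}{2k-1}}n^{\frac{2k-2}{2k-1}}+m+n\Big),
\end{equation}
where $C_1$ depends only on $s$, $k$ and $C_0$.
\end{thm}

\begin{cor}[Surfaces in $\RR^4$]\label{surfacesCor}
Consider $m$ points and $n$ smooth two-dimensional surfaces in $\RR^4$, each surface being the zero set of a polynomial of degree at most $C_0$. Suppose that no $k$ distinct points lie on more than $C_0$ of the surfaces. Let $I$ be a set of incidences such that distinct surfaces $S,S'$ have transverse tangent planes at $p$ whenever $(p,S),(p,S')\in I$. Then \eqref{mainBound} holds, with $C_1$ depending only on $k$ and $C_0$.
\end{cor}

\begin{rem}
Corollary \ref{surfacesCor} is the main theorem of \cite{Zahl} with two hypotheses deleted. The first is $m\leq n^{\frac{2k+2}{3k}}$, which is conjectured there to be unnecessary. The second is that two surfaces have at most $C_0$ common points.
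\end{rem}

A flat is the zero set of a quadratic polynomial, so the case $k=C_0=2$ gives the following bound, conjectured by T\'oth \cite[Conjecture 3]{TothV1}.

\begin{cor}[$s$-flats in $\RR^{2s}$]\label{flatsCor}
Given $m$ points and $n$ flats of dimension $s$ in $\RR^{2s}$, no two flats having more than one common point, the number of incidences is $O_s(m^{2/3}n^{2/3}+m+n)$.
\end{cor}

\subsection{Previous work}
T\'oth \cite{Toth} proved the Szemer\'edi-Trotter bound for lines in $\CC^2$, which is a special case of Corollary \ref{flatsCor}. Solymosi and Tao \cite{SolTao} treated transverse varieties of any dimension with $k=2$, using the polynomial partitions of Guth and Katz \cite{GK}, at the cost of a factor $m^\epsilon$. Sheffer, Szab\'o and Zahl \cite{SSZ} proved the Pach-Sharir bound for complex algebraic curves with the same loss.

Zahl \cite{Zahl} avoids this loss in $\RR^4$ by partitioning twice with polynomials of large degree. The points that remain lie on a surface of large degree. He analyzes its singular locus and its Gauss map, cuts it into planar pieces, and applies a variant of the crossing lemma to each piece. We know of no other proof of his theorem.

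Recently Lewko \cite{Lewko} found a short algebraic proof of a Szemer\'edi-Trotter bound for lines over any field; see also Miao and Xie \cite{MX}. Le Quang-Ham \cite{Le} extended Lewko's method to two-parameter families of plane curves. These arguments give a quick route to the theorem on complex lines, but they do not cover general surfaces in $\RR^4$ or general $k$. Tidor, Yu and Zakharov \cite{TYZak} bound incidences with higher-dimensional flats, up to logarithmic factors, in terms of how the flats concentrate near varieties.

\subsection{Proof sketch}
Take $s=2$, fix a parameter $t$, and choose $a$ with $a^4$ a large multiple of $m/t$. Evaluation at a point $p$ is a linear functional on the polynomials of degree less than $a$. Suppose for the moment that any subset $Y\subset\pts$ gives more than $|Y|/t$ independent functionals. After a linear change of variables, the functionals can then be normalized to unit vectors $v_p$ with $\sum_q\langle v_p,v_q\rangle^2\leq t$ for every $p$. The number $\langle v_p,v_q\rangle^2$ stands in for the statement that $p$ and $q$ share a cell, in a partition with $t$ points per cell.

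Call an incidence $(p,S)$ heavy if $\sum_{q\in S}\langle v_p,v_q\rangle^2\geq k$, and light otherwise. Since the surfaces have $k$ degrees of freedom, each point has $O(t^{k-1})$ heavy incidences. The light points on $S$ have nearly orthogonal vectors, which lie in a space of dimension $O(a^2)$, so there are $O(a^2)$ of them. Hence
\begin{equation}\label{tBound}
|I|\lesssim n(m/t)^{1/2}+mt^{k-1},
\end{equation}
and the best choice of $t$ gives \eqref{mainBound}.

Our assumption on the functionals fails when many points lie on a variety of low degree. We then use polynomials of higher degree for those points. Thus Step 1 (Section \ref{stepOneSec}) splits $\pts$ into layers, one for each dyadic degree, and reduces the problem to counting incidences that can be told apart by interpolation. Step 2 (Section \ref{stepTwoSec}) counts these for all layers at once. It divides a large space of polynomials among the points according to orders of vanishing. If two transverse surfaces pass through $p$, then one of them sees at least the square root of the share of $p$. On the other hand, the total that one surface can see is bounded by its Hilbert function. We never need to know which varieties contain the points.

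\subsection{Major tools and techniques}
Lemma \ref{scalingLem} is a form of the rescaling theorem of Barthe \cite{Barthe} and Forster \cite{Forster}. The use of rescaling followed by a trace inequality in incidence geometry comes from the rank bounds for design matrices in \cite{BDWY,DSW}. Dvir and Gopi \cite{DG} applied those bounds to polynomials evaluated on a point set, and this is the closest precedent we know for Step 1. Our layers are built in the manner of the principal partition of a matroid, and Lemma \ref{growthLem} is related to Kneser's theorem for products of codes \cite{MZ}.

Step 2 adapts the handicap method, introduced for the joints problem by Yu and Zhao \cite{YZ} and extended to varieties by Tidor, Yu and Zhao \cite{TYZ}. The ordering of vanishing conditions by handicaps and the product structure at a transverse point are taken from those papers. What we add is the use of interpolating polynomials to enlarge the share of each point, which is how the saving of $t^{1/2}$ in \eqref{tBound} survives.

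We prove all of these ingredients below. Apart from linear algebra and calculus, we quote only two basic facts about semialgebraic sets, both in Lemma \ref{surfaceHilbertLem}.

\subsection{Notation}
Throughout, $d=2s$ and $\NN=\{0,1,2,\ldots\}$. We write $A\lesssim B$ or $A=O(B)$ if $A\leq CB$ with $C$ depending only on $s$, $k$ and $C_0$. For a positive integer $D$, let $W_D$ be the space of real polynomials on $\RR^d$ of degree \emph{less than} $D$.

For a polynomial $F$ and a point $p$, let $F_{p,r}$ be the homogeneous part of degree $r$ of $x\mapsto F(p+x)$. The \emph{order} $\ord_pF$ is the least $r$ with $F_{p,r}\neq0$, and this $F_{p,r}$ is the \emph{initial form} of $F$ at $p$. We set $\ord_p0=\infty$. A polynomial \emph{isolates $p$ in $X$} if it equals $1$ at $p$ and vanishes on $X\setminus\{p\}$. Each point of a finite set $X$ is isolated in $X$ by a product of $|X|-1$ affine functions.

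\section{Preliminaries: Hilbert functions and rescaling}\label{prelimSec}
\subsection{Hilbert functions}
For $X\subset\RR^d$, let $H_X(D)$ be the dimension of the space of restrictions to $X$ of members of $W_D$. Equivalently, it is the dimension of the span in $W_D^*$ of the evaluations at points of $X$.

Leading monomials refer to the graded lexicographic order. By Gaussian elimination, the dimension of a finite-dimensional space of polynomials equals the number of leading monomials of its members. Call $\alpha\in\NN^d$ \emph{standard} for an ideal $J$ if $x^\alpha$ is not the leading monomial of a member of $J$. Then the codimension of $J\cap W_D$ in $W_D$ is the number of standard $\alpha$ with $|\alpha|<D$. This number is $H_X(D)$ when $J$ is the ideal $\mathbf I(X)$ of polynomials vanishing on $X$.

\begin{lem}\label{surfaceHilbertLem}
Let $S\in\sphrs$.
\begin{enumerate}[label=(\alph*)]
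\item $H_S(D)\lesssim D^s$ for all $D\geq1$.
\item If $(p,S)\in I$ and a non-zero polynomial $F$ vanishes on $S$, then the initial form of $F$ at $p$ vanishes on $T_pS$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) We use that a projection of a semialgebraic set is semialgebraic (the Tarski-Seidenberg theorem) and has no larger dimension \cite[\S2.2 and \S2.8]{BCR}. Let $\pi$ be the projection onto any $s+1$ of the coordinates. Apply the first fact to $\{(f,x)\colon\deg f\leq C_0,\ f(x)=0\}$. We get finitely many polynomials $g_i(f,z)$, independent of $S$, whose signs determine whether $z\in\pi(\{f=0\})$.

Fix $f$ with $S=\{f=0\}$, and let $g$ be the product of those $g_i(f,\cdot)$ that are not identically zero. Near a point where $g\neq0$ all the signs are constant. As $\pi(S)\subset\RR^{s+1}$ has empty interior, $g$ vanishes on $\pi(S)$. So $\mathbf I(S)$ contains a non-zero polynomial in the chosen $s+1$ variables, of degree at most some $C\lesssim1$. It follows that a standard exponent for $\mathbf I(S)$ has at most $s$ entries that are $\geq C$. There are $O(D^s)$ such exponents with $|\alpha|<D$.

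(b) Given $v\in T_pS$, choose a curve $c(\epsilon)=p+\epsilon v+o(\epsilon)$ in $S$. With $r=\ord_pF$, we have $0=F(c(\epsilon))=\epsilon^rF_{p,r}(v)+o(\epsilon^r)$.
\end{proof}

\begin{lem}\label{fatPointLem}
Let $X\subset\RR^d$ be finite and let $a,\mu$ be positive integers. The polynomials in $W_{\mu a}$ with order at least $\mu$ at every point of $X$ form a subspace of codimension at most $\mu^dH_X(a)$.
\end{lem}
\begin{proof}
Let $J$ be the ideal of polynomials with order at least $\mu$ at every point of $X$. Let $\alpha$ be standard for $J$, with $|\alpha|<\mu a$, and write $\alpha=\mu\gamma+\beta$ with $\beta\in\{0,\ldots,\mu-1\}^d$. Then $|\gamma|<a$. If $g\in\mathbf I(X)$ had leading monomial $x^\gamma$, then $x^\beta g^\mu\in J$ would have leading monomial $x^\alpha$. So $\gamma$ is standard for $\mathbf I(X)$. This leaves $H_X(a)$ choices for $\gamma$ and $\mu^d$ for $\beta$.
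\end{proof}

\begin{lem}\label{growthLem}
Let $X\subset\RR^d$ be finite, and suppose that no member of $W_{2a}$ isolates a point in $X$. Then $H_X(2a)\geq2H_X(a)$.
\end{lem}
\begin{proof}
Choose $A\subset X$ whose evaluations form a basis for the span of the evaluations of $X$ in $W_a^*$. Extend $A$ to a set $B\subset X$ with the same property in $W_{2a}^*$. We must show that $|B\setminus A|\geq|A|$.

Suppose not. Vanishing on $A$ imposes $|A|$ independent conditions on $W_a$, and vanishing on $B\setminus A$ imposes fewer. So some $g\in W_a$ vanishes on $B\setminus A$ and has $g(p)=1$ for some $p\in A$. Let $f\in W_a$ isolate $p$ in $A$. Each polynomial $(x_i-p_i)fg$ lies in $W_{2a}$ and vanishes on $B$, so it vanishes on $X$. Therefore $fg$ isolates $p$ in $X$, a contradiction.
\end{proof}

\subsection{Rescaling a family of vectors}
\begin{lem}\label{scalingLem}
Let $t$ be a positive integer and let $(u_p)_{p\in X}$ be a finite family of vectors in a Euclidean space. Suppose that $\rank(u_p)_{p\in Y}>|Y|/t$ for every non-empty $Y\subset X$. Then there is an invertible linear map $L$ such that the unit vectors $v_p=Lu_p/|Lu_p|$ satisfy
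\begin{equation*}
\sum_{q\in X}\langle v_p,v_q\rangle^2\leq t\qquad\text{for all }p\in X.
\end{equation*}
\end{lem}
\begin{proof}
For $z\in\RR^X$, put
\begin{equation*}
K(z)=\Id+\sum_pe^{z_p}u_pu_p^{\mathsf T},\qquad \Phi(z)=t\log\det K(z)-\sum_pz_p.
\end{equation*}
We first show that $\Phi$ has a minimum. Go through the indices with $z_p>0$ in decreasing order of $z_p$, and keep $p$ if $u_p$ is not in the span of the vectors already kept. Let $B$ be the set of kept indices. For $\tau\geq0$ and $Y_\tau=\{p\colon z_p>\tau\}$ we have $|B\cap Y_\tau|=\rank(u_p)_{p\in Y_\tau}$. Hence $t|B\cap Y_\tau|\geq|Y_\tau|+1$ whenever $Y_\tau\neq\emptyset$. Integrating in $\tau$, and writing $z_p^\pm=\max(\pm z_p,0)$, gives
\begin{equation*}
t\sum_{p\in B}z_p\geq\sum_pz_p^++\max_pz_p^+.
\end{equation*}
By the Cauchy-Binet formula, $\det K(z)$ is at least $\exp(\sum_{p\in B}z_p)$ times the Gram determinant of $(u_p)_{p\in B}$. The latter is positive, and there are finitely many possible $B$. So $\Phi(z)\geq\max_pz_p^++\sum_pz_p^--C$ for some $C$ independent of $z$, and $\Phi(z)\to\infty$ as $|z|\to\infty$.

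Let $z$ minimize $\Phi$, and let $K=K(z)$ and $L=K^{-1/2}$. The equation $\partial\Phi/\partial z_p=0$ reads $te^{z_p}|Lu_p|^2=1$. Thus $v_p=(te^{z_p})^{1/2}Lu_p$, and
\begin{equation*}
\sum_qv_qv_q^{\mathsf T}=tL(K-\Id)L=t(\Id-K^{-1}).
\end{equation*}
Since $K^{-1}$ is positive definite, evaluating this quadratic form at $v_p$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{mainThm} step 1: layers and weights}\label{stepOneSec}
For $S\in\sphrs$, let $X_S=\{p\colon(p,S)\in I\}$. In this section the only property of $I$ that we use is \ref{freedomItem}.

\begin{prop}\label{stepOneProp}
Let $t$ be an integer with $2\leq t\leq m$. There are a partition $\pts=\pts_0\sqcup\cdots\sqcup\pts_\ell$ and sets $A_S\subset X_S$, for $S\in\sphrs$, with the following properties.
\begin{enumerate}[label=(\Alph*)]
\item\label{smallHilbertItem} $\sum_jH_{\pts_j}(2^j)\leq2m/t$.
\item\label{isolatedItem} Every $p\in A_S\cap\pts_j$ is isolated in $A_S$ by a member of $W_{2^{j+1}}$.
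\item\label{mostIncidencesItem} $|I|\leq k\sum_S|A_S|+C_0mt^{k-1}$.
\end{enumerate}
\end{prop}

\subsection{The layers}
Let $Q_0=\pts$. For $j\geq1$, let $Q_j$ be a largest set among the subsets $Q\subset Q_{j-1}$ that maximize
\begin{equation}\label{potential}
|Q|-tH_Q(2^j).
\end{equation}
Since $t\leq m$, the set $Q_0$ also maximizes \eqref{potential} for $j=0$. Once $2^j\geq m$, the quantity \eqref{potential} equals $(1-t)|Q|$. So $Q_{\ell+1}=\emptyset$ for some $\ell$. Define $\pts_j=Q_j\setminus Q_{j+1}$ and $M_j=H_{Q_j}(2^j)$.

No member of $W_{2^{j+1}}$ isolates a point in $Q_{j+1}$, because deleting such a point would raise the quantity that $Q_{j+1}$ maximizes by $t-1$. Lemma \ref{growthLem} therefore gives $H_{Q_{j+1}}(2^j)\leq M_{j+1}/2$. Comparing $Q_j$ with its subset $Q_{j+1}$ in \eqref{potential}, we get
\begin{equation*}
M_j\leq\frac{|\pts_j|}{t}+H_{Q_{j+1}}(2^j)\leq\frac{|\pts_j|}{t}+\frac{M_{j+1}}2.
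\end{equation*}
Summing over $j$ yields $\sum_jM_j\leq2m/t$. As $\pts_j\subset Q_j$, this proves \ref{smallHilbertItem}.

\subsection{The weights}
Let $U_j$ be the space of polynomials in $W_{2^{j+1}}$ that vanish on $Q_{j+1}$. For $p\in\pts_j$, let $u_p\in U_j^*$ be evaluation at $p$. If $Y\subset\pts_j$ is non-empty, then $Y\cup Q_{j+1}$ is a subset of $Q_j$ larger than $Q_{j+1}$, so it is not a maximizer at stage $j+1$. This means that
\begin{equation*}
\rank(u_p)_{p\in Y}=H_{Y\cup Q_{j+1}}(2^{j+1})-H_{Q_{j+1}}(2^{j+1})>|Y|/t.
\end{equation*}
Give $U_j^*$ any inner product, and apply Lemma \ref{scalingLem} to obtain unit vectors $(v_p)_{p\in\pts_j}$. Put $w(p,q)=\langle v_p,v_q\rangle^2$ if $p$ and $q$ lie in the same layer, and $w(p,q)=0$ otherwise. Then
\begin{equation*}
0\leq w(p,q)\leq1,\qquad\sum_{q\in\pts}w(p,q)\leq t.
\end{equation*}
An incidence $(p,S)\in I$ is \emph{heavy} if $\sum_{q\in X_S}w(p,q)\geq k$, and \emph{light} otherwise.

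\subsection{Heavy incidences}
Let $(p,S)$ be heavy. After any $k-1$ or fewer points are removed from $X_S$, the remaining points still have total weight $w(p,\cdot)$ at least $1$. Choosing $q_1,\ldots,q_{k-1}$ one at a time, we see that
\begin{equation*}
\sum_{\substack{q_1,\ldots,q_{k-1}\in X_S\\ p,q_1,\ldots,q_{k-1}\text{ distinct}}}w(p,q_1)\cdots w(p,q_{k-1})\geq1.
\end{equation*}
Fix $p$ and sum over the sets $S$ for which $(p,S)$ is heavy. By \ref{freedomItem}, each tuple occurs at most $C_0$ times, so the total is at most $C_0t^{k-1}$. Hence there are at most $C_0mt^{k-1}$ heavy incidences.

\subsection{Light incidences}
Fix $S$ and $j$, and let $Y$ be the set of $p\in\pts_j$ for which $(p,S)$ is a light incidence. The Gram matrix of $(v_p)_{p\in Y}$ has trace $|Y|$, and the squares of its entries sum to at most $k|Y|$. The Cauchy-Schwarz inequality for its non-zero eigenvalues shows that its rank is at least $|Y|/k$. So we can choose at least $|Y|/k$ points of $Y$ whose functionals $u_p$ are linearly independent. Let $A_S$ be the union over $j$ of the chosen points. Then \ref{mostIncidencesItem} holds.

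We prove \ref{isolatedItem} by induction on $j$. Let $p\in A_S\cap\pts_j$. By independence, some $f\in U_j$ isolates $p$ in $A_S\cap\pts_j$, and $f$ vanishes on all later layers. For each $q\in A_S$ in an earlier layer, we already have $f_q\in W_{2^j}$ isolating $q$ in $A_S$. Then $f-\sum_qf(q)f_q$ isolates $p$ in $A_S$. This completes the proof of Proposition \ref{stepOneProp}.\qed

\section{Proof of Theorem \ref{mainThm} step 2: orders of vanishing}\label{stepTwoSec}
In this section we use Properties \ref{smoothItem} and \ref{transverseItem} of $I$.

\begin{prop}\label{stepTwoProp}
Suppose that a partition $\pts=\pts_0\sqcup\cdots\sqcup\pts_\ell$ and sets $A_S\subset X_S$ satisfy \ref{isolatedItem}. Let $M=\sum_jH_{\pts_j}(2^j)$. Then
\begin{equation*}
\sum_{S\in\sphrs}|A_S|\lesssim nM^{1/2}+m.
\end{equation*}
\end{prop}

Let $n_p$ be the number of $S$ with $p\in A_S$. Deleting the points with $n_p\leq1$ lowers $\sum_S|A_S|$ by at most $m$, preserves \ref{isolatedItem}, and does not increase $M$. So we may assume that $\pts\neq\emptyset$ and that $n_p\geq2$ for all $p$. Our goal is to show that $R=\sum_pn_p$ satisfies $R\lesssim nM^{1/2}$.

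Fix a power of two $D\geq\max(m,2^\ell)$, and let $N=\dim W_D$, so that $N\gtrsim D^{2s}$. For $p\in\pts_j$, set $\mu_p=D/2^j$.

\subsection{Sharing the polynomials among the points}
Let $h\in\ZZ^{\pts}$; its entries are the handicaps. For $p\in\pts$ and $r\geq0$, define
\begin{equation*}
G_p^r=\{F_{p,r}\colon F\in W_D,\ \ord_qF\geq r+h_q-h_p\text{ for all }q\in\pts\},\qquad G_p=\bigoplus_{r\geq0}G_p^r.
\end{equation*}
We call a polynomial $F$ as in this definition a \emph{lift} of $F_{p,r}$. If $r\geq1$ and $F$ is a lift of $\varphi\in G_p^r$, then $\partial_iF$ is a lift of $\partial_i\varphi\in G_p^{r-1}$, since differentiation lowers each order by at most one. So $G_p$ is closed under differentiation.

\begin{lem}\label{handicapLem}
There is a choice of $h$ for which $\dim G_p\geq Nn_p/R$ for all $p\in\pts$.
\end{lem}
\begin{proof}
For $v\in\ZZ^{\pts}$, let $V(v)=\{F\in W_D\colon\ord_qF\geq v_q\text{ for all }q\}$. Let $\one$ be the all-ones vector and $e_p$ the $p$-th unit vector. On the set of $h\in\ZZ^{\pts}$ with no positive entry, consider
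\begin{equation*}
\Psi(h)=\sum_{\lambda=0}^\infty\dim V(h+\lambda\one)+\frac NR\sum_qn_qh_q.
\end{equation*}
Let $h^*=\max_qh_q$. A non-zero member of $W_D$ has order less than $D$ everywhere, so the first sum is at most $N(D-h^*)$. The second term is at most $Nh^*$. Thus $R\Psi$ is integer-valued and bounded above, and it attains its maximum.

Since $V(h-\one)=W_D$, we have $\Psi(h-\one)=\Psi(h)$. So there is a maximizer $h$ with all entries negative. For this $h$, the inequality $\Psi(h+e_p)\leq\Psi(h)$ says that
\begin{equation*}
\sum_{\lambda=0}^\infty\big(\dim V(h+\lambda\one)-\dim V(h+\lambda\one+e_p)\big)\geq Nn_p/R.
\end{equation*}
Put $r=h_p+\lambda$. If $r<0$, the summand is zero. If $r\geq0$, it equals $\dim G_p^r$, because $F\mapsto F_{p,r}$ maps $V(h+\lambda\one)$ onto $G_p^r$ with kernel $V(h+\lambda\one+e_p)$.
\end{proof}

From now on we fix this $h$. The next lemma will be used twice to show that polynomials attached to different points are independent.

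\begin{lem}\label{independenceLem}
Let $A\subset\pts$. For each $p\in A$, let $T_p$ be a linear subspace of $\RR^d$ and let $\fam_p$ be a finite family of non-zero polynomials. Suppose that
\begin{enumerate}[label=(\arabic*)]
\item $\ord_qE-h_q>\ord_pE-h_p$ for all $E\in\fam_p$ and $q\in A\setminus\{p\}$;
\item the initial forms at $p$ of the members of $\fam_p$ are linearly independent on $T_p$.
\end{enumerate}
Let $F$ be a non-trivial linear combination of the members of all the families. Then there are $p\in A$ and $E\in\fam_p$ such that $\ord_pF=\ord_pE$ and the initial form of $F$ at $p$ does not vanish identically on $T_p$.
\end{lem}
\begin{proof}
Among the pairs $(p,E)$ such that $E\in\fam_p$ occurs in $F$, choose one minimizing $\ord_pE-h_p$. Let $r=\ord_pE$. Every member of $\fam_p$ that occurs has order at least $r$ at $p$. If $E'\in\fam_q$ occurs and $q\neq p$, then $\ord_pE'-h_p>\ord_qE'-h_q\geq r-h_p$, so $\ord_pE'>r$. Hence $\ord_pF\geq r$, and $F_{p,r}$ is a non-trivial combination of initial forms of members of $\fam_p$. Now apply (2).
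\end{proof}

\subsection{Forms of low degree}
Define
\begin{equation*}
g_p=\sum_{r<d\mu_p}\dim G_p^r,\qquad\theta_p=g_p/\mu_p^{d}.
\end{equation*}
Since $G_p$ is non-zero and closed under differentiation, it contains the constants. So $\theta_p>0$.

\begin{lem}\label{thetaLem}
$\sum_{p\in\pts}\theta_p\lesssim M$.
\end{lem}
\begin{proof}
Fix $j$ and let $\mu=D/2^j$. For each $p\in\pts_j$ and each $r<d\mu$, take a basis of $G_p^r$ and lift it. Multiply each lift by a polynomial of degree less than $m$ that isolates $p$ in $\pts_j$. We obtain a family $\fam_p$ of $g_p$ polynomials in $W_{2D}\subset W_{dD}$, each of order less than $d\mu$ at $p$.

The multiplier preserves the initial form at $p$ and raises the order at every other point of $\pts_j$. So Lemma \ref{independenceLem} applies with $A=\pts_j$ and $T_p=\RR^d$. It shows that no non-trivial combination of these polynomials has order at least $d\mu$ at every point of $\pts_j$. Since $dD=d\mu\cdot2^j$, Lemma \ref{fatPointLem} gives
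\begin{equation*}
\sum_{p\in\pts_j}g_p\leq(d\mu)^dH_{\pts_j}(2^j).
\end{equation*}
Divide by $\mu^d$ and sum over $j$.
\end{proof}

\subsection{Using transversality}
We say that a subspace $T\subset\RR^d$ is \emph{large at $p$} if there are at least $(\dim G_p/\theta_p)^{1/2}$ products $\varphi\psi$ that are linearly independent on $T$, where each $\varphi\in G_p$ is homogeneous and each $\psi$ is a homogeneous polynomial of degree less than $s\mu_p$.

\begin{lem}\label{transverseLem}
If $T$ and $T'$ are complementary $s$-dimensional subspaces of $\RR^d$, then at least one of them is large at $p$.
\end{lem}
\begin{proof}
Write $\mu=\mu_p$. Choose linear coordinates $(x,y)\in\RR^s\times\RR^s$ with $T=\{y=0\}$ and $T'=\{x=0\}$. Let $B\subset\NN^d$ be the set of exponents of leading monomials of homogeneous members of $G_p$. Then $|B|=\dim G_p$, and $g_p$ elements of $B$ satisfy $|\alpha|<d\mu$. If $\varphi$ has leading exponent $\alpha$ and $\alpha_i>0$, then $\partial_i\varphi$ has leading exponent $\alpha-e_i$. So $B$ is closed under decreasing coordinates.

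Let $\Gamma=\{\gamma\in\NN^d\colon\mu\gamma\in B\}$. If $\alpha\in B$ is written as $\mu\gamma+\beta$ with $\beta\in\{0,\ldots,\mu-1\}^d$, then $\gamma\in\Gamma$, $\beta\in B$ and $|\beta|<d\mu$. Therefore $\dim G_p\leq|\Gamma|\,g_p$. Moreover $\Gamma\subset\Gamma_1\times\Gamma_2$, where
\begin{equation*}
\Gamma_1=\{\gamma\in\NN^s\colon(\gamma,0)\in\Gamma\},\qquad\Gamma_2=\{\gamma\in\NN^s\colon(0,\gamma)\in\Gamma\}.
\end{equation*}
The two cases being alike, suppose that $|\Gamma_1|\geq|\Gamma|^{1/2}$.

For $\gamma\in\Gamma_1$, choose a homogeneous $\varphi_\gamma\in G_p$ with leading monomial $x^{\mu\gamma}$. As $\gamma$ ranges over $\Gamma_1$ and $\beta$ over $\{0,\ldots,\mu-1\}^s$, the restrictions of $\varphi_\gamma x^\beta$ to $T$ have the distinct leading monomials $x^{\mu\gamma+\beta}$. So they are linearly independent, and their number is
\begin{equation*}
\mu^s|\Gamma_1|\geq\mu^s(\dim G_p/g_p)^{1/2}=(\dim G_p/\theta_p)^{1/2}.\qedhere
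\end{equation*}
\end{proof}

Let $A_S'$ be the set of $p\in A_S$ for which $T_pS$ is large at $p$. By \ref{transverseItem} and Lemma \ref{transverseLem}, each point $p$ lies in at least $n_p-1\geq n_p/2$ of the sets $A_S'$.

\subsection{Counting on one variety}
\begin{lem}\label{oneSurfaceLem}
For every $S\in\sphrs$, we have $\sum_{p\in A_S'}(\dim G_p/\theta_p)^{1/2}\lesssim D^s$.
\end{lem}
\begin{proof}
Let $p\in A_S'\cap\pts_j$. By \ref{isolatedItem}, some $f_p\in W_{2^{j+1}}$ isolates $p$ in $A_S$. For each of the products $\varphi\psi$ showing that $T_pS$ is large at $p$, choose a lift $F$ of $\varphi$ and form
\begin{equation*}
E(x)=F(x)\,\psi(x-p)\,f_p(x)^{s\mu_p}.
\end{equation*}
Let $\fam_p$ be the family of these polynomials. Since $\mu_p2^j=D$, they lie in $W_{(3s+1)D}$. The initial form of $E$ at $p$ is $\varphi\psi$. At any other point $q\in A_S$,
\begin{equation*}
\ord_qE\geq\deg\varphi+h_q-h_p+s\mu_p>\ord_pE+h_q-h_p,
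\end{equation*}
because $\deg\psi<s\mu_p$. So Lemma \ref{independenceLem} applies with $A=A_S'$ and $T_p=T_pS$. Together with Lemma \ref{surfaceHilbertLem}(b), it shows that no non-trivial combination of these polynomials vanishes on $S$. Their number is therefore at most $H_S((3s+1)D)$, which is $O(D^s)$ by Lemma \ref{surfaceHilbertLem}(a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{stepTwoProp}]
By Lemma \ref{handicapLem}, $\dim G_p\gtrsim D^{2s}n_p/R$. Insert this in Lemma \ref{oneSurfaceLem}, cancel $D^s$, and sum over $S$. Each $p$ appears at least $n_p/2$ times, so
\begin{equation*}
\sum_pn_p^{3/2}\theta_p^{-1/2}\lesssim nR^{1/2}.
\end{equation*}
H\"older's inequality and Lemma \ref{thetaLem} now give
\begin{equation*}
R=\sum_pn_p\leq\Big(\sum_pn_p^{3/2}\theta_p^{-1/2}\Big)^{2/3}\Big(\sum_p\theta_p\Big)^{1/3}\lesssim n^{2/3}R^{1/3}M^{1/3}.
\end{equation*}
Hence $R\lesssim nM^{1/2}$.
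\end{proof}

\section{Proof of Theorem \ref{mainThm} step 3: choosing $t$}
If $m\leq1$ then $|I|\leq n$, so assume that $m\geq2$. Propositions \ref{stepOneProp} and \ref{stepTwoProp} show that
\begin{equation*}
|I|\lesssim n(m/t)^{1/2}+mt^{k-1}\qquad\text{for every integer }t\text{ with }2\leq t\leq m.
\end{equation*}
Let $\tau=(n^2/m)^{1/(2k-1)}$.
\begin{itemize}
\item If $\tau<2$, then $n\lesssim m^{1/2}$, and $t=2$ gives $|I|\lesssim m$.
\item If $\tau>m$, then $m^k<n$, and $t=m$ gives $|I|\lesssim n$.
\item Otherwise $t=\lfloor\tau\rfloor$ gives $|I|\lesssim m\tau^{k-1}=m^{\frac{k}{2k-1}}n^{\frac{2k-2}{2k-1}}$.
\end{itemize}
This proves Theorem \ref{mainThm}.\qed

\begin{rem}
The theorem remains true for $s$-dimensional sets in $\RR^{d'}$ with $d'>2s$, if $C_1$ may also depend on $d'$. A generic linear map $\pi\colon\RR^{d'}\to\RR^{2s}$ is surjective, and it is injective on $\pts$, on each $T_pS$, and on each sum $T_pS+T_pS'$ arising in \ref{transverseItem}. Replace $p$, $S$ and $T_pS$ by their images, keeping $\sphrs$ as the index set and $I$ as the incidence relation. The geometry of $S$ entered the proof only through Lemma \ref{surfaceHilbertLem}. That lemma holds in $\RR^{d'}$ with the same proof, and both of its parts pass to $\pi(S)$ on composing polynomials with $\pi$. Thus the factor $m^\epsilon$ can be removed from the bound of Solymosi and Tao \cite{SolTao}, with larger constants in the linear terms.
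\end{rem}

\section{Open problems and future work}
\subsection{Positive characteristic}
Step 1 depends on the positivity of an inner product. It would be interesting to find a substitute that works over fields of large characteristic, and so to extend the theorem of Lewko \cite{Lewko} to transverse flats of higher dimension.

\subsection{The exponent for $k\geq3$}
For $k=2$ the bound \eqref{mainBound} is sharp, as one sees by extending the lines of an extremal planar configuration to generic $s$-flats. For $k\geq3$ we do not know the correct exponent. Our count of heavy incidences uses only Property \ref{freedomItem}, and one might hope to improve it when $\sphrs$ is drawn from an algebraic family of small dimension.

\end{document}
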